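\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\sX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
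\newcommand{\fw}{\mathfrak w}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Supersingular fibres in families of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every family of K3 surfaces over a number field with at least ten moduli has smooth supersingular fibres modulo every large prime. The number ten is optimal. The result comes from an asymptotic mass formula for arbitrary subvarieties of more than half dimension in an orthogonal Shimura variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

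The mass formula of Deuring and Eichler says that there are about $p/12$ supersingular elliptic curves in characteristic $p$. It follows that a non-isotrivial family of elliptic curves over a number field has a smooth supersingular fibre modulo every large prime, because the $j$-map omits only a bounded number of values. In this article we study the same problem for K3 surfaces.

The moduli space of polarized K3 surfaces has dimension $19$, and its supersingular locus has codimension $10$. Counting dimensions leads to the following question.

\begin{question}\label{question}
Does every family of K3 surfaces over a number field with at least ten moduli have a smooth supersingular fibre modulo every large prime?
\end{question}

Van der Geer--Katsura \cite{GK} and Ekedahl--van der Geer \cite[Theorem 1.1]{EG} showed that the class of the supersingular locus is a positive multiple of the tenth power of the Hodge class. This answers the question for families with a \emph{complete} base. In general, the family omits a divisor of its closure in the moduli space, and the cycle class does not prevent the whole intersection from lying on that divisor. The divisor is arbitrary, since one may shrink the base. The intersection along it may have excess dimension, or multiplicities which grow with $p$.

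We answer Question \ref{question} affirmatively, for a wider class of families.

\begin{definition}\label{K3type}
A \emph{family of K3 type} is a smooth projective morphism $f\colon\sX\to B$ over $\Qbar$, with $B$ smooth and connected, whose fibres are connected and have $h^{2,0}=1$. Its \emph{number of moduli} $m$ is the generic rank of the period map of $H^2$. We write $b_2$ and $\rho$ for the second Betti number and the Picard number of the geometric generic fibre. A fibre over a finite field is \emph{supersingular} if all eigenvalues of Frobenius on $H^2(\,\cdot\,,\Q_\ell(1))$ are roots of unity.
\end{definition}

For K3 surfaces this is the usual notion of supersingularity.

\begin{theorem}[Theorem \ref{families}]\label{intro families}
Let $f\colon \sX\to B$ be a family of K3 type with $2m>b_2-\rho-2$. Then the reduction of $f$ modulo every sufficiently large prime has a supersingular fibre.
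\end{theorem}

The theorem applies to every dense open subset of $B$. Thus the supersingular fibres in any infinite set of characteristics are Zariski dense in a spreading-out of $B$. Besides K3 surfaces, it covers projective irreducible symplectic varieties and all surfaces with $p_g=1$.

\begin{corollary}[Corollary \ref{K3}]
Question \ref{question} has a positive answer. The corresponding statement for nine moduli is false.
\end{corollary}

These results follow from a count on Shimura varieties. Let $S$ be a connected Shimura variety of neat level attached to a rational quadratic space of signature $(n,2)$. Let $\lambda$ be its Hodge line bundle, and let $\omega$ be the Chern form of the Hodge metric on $\lambda$. For a subvariety $M\subset S$ put $\vol(M)=\int_{M(\C)}\omega^{\dim M}$.

For $0\le d<n/2$, the supersingular locus of the reduction $S_p$ contains a projective subvariety $Z_{d,p}$ of pure dimension $d$, the locus of Artin invariant at most $d+1$ (see Appendix \ref{appendix}). Its branches are smooth. We put $\deg Z_{d,p}=\lambda^d\cdot Z_{d,p}$.

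\begin{theorem}[Mass formula, Theorem \ref{mass}]\label{intro mass}
Let $M\subset S$ be a smooth irreducible locally closed subvariety over $\Qbar$, of codimension $d<n/2$. Let $\tau_p(M)$ be the number of pairs consisting of a point $x\in M_p(\overline\F_p)$ and a branch of $Z_{d,p}$ through $x$ which is transversal to $M_p$. Then
\[
\lim_{p\to\infty}\frac{\tau_p(M)}{\deg Z_{d,p}}=\frac{\vol(M)}{\vol(S)}.
\]
\end{theorem}

There is no hypothesis on the boundary of $M$, or on its position relative to the special subvarieties of $S$.

The main tool is Theorem \ref{null}. It concerns any sequence of $d$-cycles in characteristics $p\to\infty$ which is invariant under Hecke correspondences. It says that such cycles have negligible contact with every fixed subscheme of codimension greater than $d$, counting multiplicities and excess components. The reason is that the contact grows linearly along a Hecke orbit, while an interpolation argument bounds it by a smaller power of the degree.

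This alone does not exclude that $Z_{d,p}$ is highly tangent to the closure of $M$ at a few boundary points. We therefore apply Theorem \ref{null} to the image of $Z_{d,p}$ under its Gauss map. There, tangency to $M$ is a condition of codimension greater than $d$.

\begin{remark}
We briefly describe related work. Cavalieri--Pries \cite{CP} proved mass formulas for non-ordinary curves in one-dimensional families of cyclic covers of $\PP^1$. Urbanik--Yang \cite{UY} study the supersingular loci of orthogonal Shimura varieties as $p$ varies, in the opposite direction of non-density.

Over $\C$, the density of intersections with special subvarieties which are allowed by dimension is studied in \cite{BKU,ES,KU}, and their equidistribution in \cite{TT}. Theorem \ref{intro mass} is an analogue in which the special subvarieties are replaced by the supersingular loci of varying characteristic. The analytic topology, which is central in those works, is not available here.

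Three ingredients of our proof have earlier models. The use of prime-to-$p$ Hecke symmetry to study strata goes back to Chai \cite{Ch}. Lemma \ref{interpolation} is in the spirit of the interpolation estimates of Chardin--Philippon \cite{ChP}. Removing multiplicities by lifting to a space of tangent directions is the method of Yamanoi \cite{Ya} in Nevanlinna theory.
\end{remark}

Our proof gives no explicit lower bound for $p$. It also does not treat $d=n/2$, where the dimension of the supersingular locus depends on $p$. For families with fewer moduli we ask the following.

\begin{question}
Suppose that a family of K3 surfaces has $m\le(20-\rho)/2$ moduli, and that the connected monodromy group of its transcendental part is the full special orthogonal group. Does it have a fibre of height at least $m+1$ modulo every large prime?
\end{question}

Throughout, objects over $\Qbar$ are spread out over a localized ring of integers. A subscript $p$ denotes the geometric fibre at a place of $\Qbar$ of residue characteristic $p$. Statements about large $p$, and limits in $p$, are meant uniformly in the place above $p$.

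\section{Hecke-invariant cycles}

In this section we fix a sequence of places with $p\to\infty$, and a non-principal ultrafilter on it. The symbol $\lim$ and the words ``almost all $p$'' refer to this ultrafilter.

\subsection{Limits of intersection numbers}

\begin{setup}\label{setup}
Let $X$ be a smooth irreducible quasi-projective variety of dimension $N$ over $\Qbar$. Let $\pi\colon X\to\PP^N$ be a quasi-finite morphism, and put $H=\pi^*\sO(1)$. This is an ample line bundle. For each $p$, let $C_p$ be an effective $d$-cycle on $X_p$ with projective components. Let $w_p>0$ be numbers such that $(H^d\cdot C_p)/w_p$ is bounded, and denote the limit of this ratio by $h$.
\end{setup}

For a closed subset $W\subset X$, let $C_p^W$ be the part of $C_p$ contained in $W_p$, and put
\[
\mu_0(W)=\lim\,(H^d\cdot C_p^W)/w_p .
\]
We call $W$ \emph{$0$-null} if $\mu_0(W)=0$. Let $P(0)$ be the statement that every proper closed subset is $0$-null. We assume $P(0)$ in the rest of this subsection.

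A \emph{model} $\beta\colon X'\to X$ is a composite of blow-ups with smooth centres, defined over $\Qbar$. By Hironaka's theorem, any finitely many nonzero ideal sheaves $\fa$ on $X$ become invertible on one model. We write $D_\fa$ for the corresponding effective divisors, and we omit pullbacks from the notation. Let $C'_p$ be the strict transform of $C_p$, where components lying in the images of the centres are dropped.

We use the following uniform bound. Let $U$ be a smooth quasi-projective variety over $\Qbar$, let $A$ be ample on $U$, and let $\gamma\in\CH^j(U)_\Q$. Then there is a constant $c$ such that
\begin{equation}\label{bound}
|\gamma\cdot\alpha|\le c\,(A^j\cdot\alpha)
\end{equation}
for all large $p$ and all effective $j$-cycles $\alpha$ on $U_p$ with projective components. Indeed, $\gamma$ is a polynomial in Chern classes of globally generated bundles. The value on $\alpha$ of each monomial lies between $0$ and the value of the corresponding monomial in first Chern classes, by the positivity of Schur polynomials \cite[Example 12.1.7]{Fu}.

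Each model carries an ample divisor $A=aH-E$ with $E$ effective and exceptional. For each component of $C_p$ which is not dropped, the degree of its strict transform against $A^jH^{d-j}$ is at most $a^j$ times its $H$-degree. Hence, for $j\le d$ and $\gamma\in\CH^j(X')_\Q$, the limit
\[
\br{\gamma}=\lim\,(\gamma\cdot H^{d-j}\cdot C'_p)/w_p
\]
is finite. By $P(0)$, it does not change if we drop the components lying in a fixed proper closed subset of $X$. So it is unchanged by pullback to a higher model, and
\begin{equation}\label{positive}
\br{G\,L_2\cdots L_j}\ge0\qquad\text{if $G$ is effective and the $L_i$ are semiample.}
\end{equation}
Note that $\br{1}=h$, and that $\br{\gamma H}=\br{\gamma}$ if $j<d$.

\begin{definition}
Let $1\le j\le d$. A proper closed subset $W\subset X$ is \emph{$j$-null} if $\br{G\,L_2\cdots L_j}=0$ for all divisors $G,L_2,\dots,L_j$ on any model such that $G$ is supported over $W$. Let $P(j)$ be the statement that every closed subset of codimension greater than $j$ is $j$-null.
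\end{definition}

By \eqref{positive}, it suffices to check that $\br{D_{I_W}A^{j-1}}=0$ for one ample $A$ on each model on which the ideal $I_W$ of $W$ is invertible. Closed subsets and finite unions of $j$-null sets are $j$-null.

\begin{lemma}\label{pushforward}
Assume $P(0)$ and $P(j)$. Then $\br{\gamma}=\br{\beta_*\gamma}$ for every model $\beta\colon X'\to X$ and every $\gamma\in\CH^j(X')_\Q$.
\end{lemma}

\begin{proof}
We may assume $j\ge1$. First suppose that $\gamma$ is supported over a closed set $W$ of codimension greater than $j$. We claim that $\br\gamma=0$. After passing to a higher model, the preimage of $W$ is a union of smooth divisors $E_i$. Then $\gamma$ is a sum of pushforwards of classes $\gamma_i\in\CH^{j-1}(E_i)_\Q$. Drop the components of $C_p$ lying in $W_p$. The class $E_i\cdot H^{d-j}\cdot C_p'$ is now represented by an effective $(j-1)$-cycle on $E_{i,p}$. Its degree divided by $w_p$ has limit zero, because $W$ is $j$-null. The claim follows from \eqref{bound} on $E_i$.

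Now consider one blow-up $\beta_1$ in the tower defining $X'$, with centre of codimension $r$. By the blow-up formula \cite[\S6.7]{Fu}, the kernel of $\beta_{1*}$ on $\CH^j$ is spanned by pushforwards of classes $\zeta^k\alpha$ from the exceptional divisor. Here $\zeta$ is the tautological class, $0\le k\le r-2$, and $\alpha$ is a cycle of codimension $j-1-k$ on the centre. Such an $\alpha$ has codimension $r+j-1-k>j$ in the ambient variety, and so its image in $X$ has codimension greater than $j$. By the claim, $\br{\gamma-\beta_1^*\beta_{1*}\gamma}=0$. Induction on the length of the tower finishes the proof.
\end{proof}

Let $1\le j\le d$, and assume $P(i)$ for all $i<j$. For an ideal $\fa$ whose zero set has codimension at least $j$, put
\[
e(\fa)=-\br{(-D_\fa)^j}.
\]
By $P(j-1)$, the bracket of a product of $j$ divisors vanishes if both $D_\fa$ and $H$ are among the factors. So for every $a$ we have
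\begin{equation}\label{e}
e(\fa)=a^jh-\br{(aH-D_\fa)^j}.
\end{equation}

\begin{lemma}\label{calculus}
Assume $P(i)$ for all $i<j$. Let all zero sets below have codimension at least $j$.
\begin{itemize}
\item[(i)] If $\fa\subset\fb$, then $e(\fa)\ge e(\fb)\ge0$. Moreover $e(\fa^k)=k^je(\fa)$.
\item[(ii)] If $\fa$ and $\fb$ agree outside a $j$-null set, then $e(\fa)=e(\fb)$. If the zero set of $\fa+\fb$ is $j$-null, then $e(\fa\fb)=e(\fa)+e(\fb)$.
\item[(iii)] A closed set $W$ is $j$-null if and only if $e(I_W)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For large $a$, the divisors $aH-D_\fa\le aH-D_\fb\le aH$ are globally generated. So (i) follows from \eqref{positive} and \eqref{e}.

The first part of (ii) is immediate from the definition. For the second, put $G=D_{\fa+\fb}$. The divisors $D_\fa-G$ and $D_\fb-G$ have disjoint supports, and $G$ lies over a $j$-null set. So all mixed terms of $\br{(D_\fa+D_\fb)^j}$ vanish.

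For (iii), suppose that $e(I_W)=0$, and put $D=D_{I_W}$. By (i), $e$ vanishes on every ideal whose zero set lies in $W$. Take a model with an ample divisor $A=aH-E$ as above. Replacing $A$ by a multiple, we may assume that $E=D_\fb$ for an ideal $\fb$ on $X$. For $k\ge1$ put $\fc=\fb+I_W^k$. On a higher model we have
\[
kD=D_\fc+D',\qquad E=D_\fc+E',
\]
where $D'$ and $E'$ are effective and disjoint. Therefore
\[
k\br{DA^{j-1}}=\br{D_\fc A^{j-1}}+\br{(kD-D_\fc)(aH-D_\fc)^{j-1}}.
\]
Since $e(I_W^x\fc^y)=0$ for all integers $x,y\ge0$, all monomials of degree $j$ in $D$ and $D_\fc$ have bracket zero. The terms involving $H$ vanish by $P(j-1)$. So the second summand is zero. The first is at most $\br{EA^{j-1}}$, which is independent of $k$. Letting $k\to\infty$ gives $\br{DA^{j-1}}=0$. The converse is clear.
\end{proof}

\subsection{An interpolation estimate}

\begin{lemma}\label{interpolation}
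Let $1\le j\le d$ and $j<r\le N$. Assume $P(i)$ for all $i<j$, and assume that every closed subset of codimension greater than $r$ is $j$-null. Then there is a constant $c$ such that
\[
e(I_\Sigma\cdot\sO_X)\le c\,(\deg\Sigma)^{j/r}
\]
for every reduced closed subscheme $\Sigma\subset\PP^N$ of pure codimension $r$.
\end{lemma}

\begin{proof}
Put $b=\deg\Sigma$ and $\delta_0=\lceil(2^Nb)^{1/r}\rceil$. Choose $a\ge\delta_0$ such that $I_\Sigma(a)$ is globally generated. For an integer $\delta$ with $\delta_0\le\delta\le a$, consider the forms of degree $k\delta$ which vanish to order at least $k$ at the generic points of $\Sigma$.

In general affine coordinates, this condition says that all partial derivatives of order less than $k$ in the first $r$ variables vanish on $\Sigma$. The number of linear conditions is therefore at most
\[
\frac{k^r}{r!}\cdot\frac{b\,(k\delta)^{N-r}}{(N-r)!}+o(k^N)\qquad(k\to\infty).
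\]
These forms are the sections of the multiples of one divisor on a model of $\PP^N$. By the count, its volume is at least $\delta^N-\binom Nr b\,\delta^{N-r}>0$.

Let $\fb_\delta$ be the ideal generated by these forms, and put $Q_\delta=\delta H-\frac1kD_{\fb_\delta}$. This is a semiample $\Q$-divisor on a model of $\PP^N$. The volume of a big divisor is the limit of the normalized self-intersections of the moving parts of its sufficiently divisible multiples \cite[Theorem 11.4.11]{La}. So we can choose one $k$ such that
\[
Q_\delta^N\ge\delta^N-2^Nb\,\delta^{N-r}\qquad(\delta_0\le\delta\le a).
\]
Since $Q_\delta$ is nef and $\delta H-Q_\delta$ is effective, we have $Q_\delta^N\le\delta^{N-i}\,Q_\delta^iH^{N-i}$. Hence
\begin{equation}\label{loss}
\delta^i-Q_\delta^iH^{N-i}\le 2^Nb\,\delta^{i-r}.
\end{equation}

The cycles $\pi_*C_p$ on $\PP^N$ also satisfy $P(i)$ for $i<j$. Indeed, every model of $\PP^N$ is dominated by a model of $X$, the brackets agree by the projection formula, and taking preimages under $\pi$ does not lower codimension. Lemma \ref{pushforward} on $\PP^N$ gives
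\[
\br{Q_\delta^i}=h\,(Q_\delta^iH^{N-i})\qquad(i<j).
\]

Put $\epsilon(\delta)=h\delta^j-\br{Q_\delta^j}$. Since $\fb_\delta\subset\fb_{\delta+1}$, the divisor $Q_{\delta+1}-Q_\delta-H$ is effective. So $\br{Q_{\delta+1}^j}\ge\br{(Q_\delta+H)^j}$ by \eqref{positive}. Together with \eqref{loss}, this gives
\[
\epsilon(\delta+1)\le\epsilon(\delta)+\sum_{i<j}\binom ji\bigl(h\delta^i-\br{Q_\delta^i}\bigr)
\le\epsilon(\delta)+2^{j+N}hb\,\delta^{j-1-r}.
\]
We have $\epsilon(\delta_0)\le h\delta_0^j$. As $r>j$, we also have $\sum_{\delta\ge\delta_0}\delta^{j-1-r}\le2\delta_0^{j-r}$. Summing, we get
\[
\epsilon(a)\le(1+2^{j+1})\,h\,\delta_0^j .
\]
Finally, $\fb_a$ agrees with $I_\Sigma^k$ outside the singular locus of $\Sigma$, whose preimage in $X$ is $j$-null. So $\epsilon(a)=e(I_\Sigma\cdot\sO_X)$ by \eqref{e}.
\end{proof}

\subsection{Equidistribution}

A \emph{correspondence} on $X$ is a pair of finite \'etale morphisms $s,t\colon X_1\to X$ with $X_1$ connected. If $R\subset X$ is an irreducible closed subvariety, its \emph{translates} are the images under $t$ of the irreducible components of $s^{-1}(R)$.

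\begin{definition}\label{invariant}
The cycles $C_p$ are \emph{Hecke-invariant} if there are a set of correspondences, and a real-valued function $\deg$ on irreducible closed subvarieties of $X$, with the following properties.
\begin{itemize}
\item[(H1)] For each correspondence, $s^*H\cong t^*H$, and $s^*C_p=t^*C_p$ for almost all $p$.
\item[(H2)] The number $\deg R$ is at least the degree of the closure of $\pi(R)$. For each correspondence and each irreducible closed $R_1\subset X_1$,
\[
[R_1:s(R_1)]\,\deg s(R_1)=[R_1:t(R_1)]\,\deg t(R_1).
\]
\item[(H3)] For every $R$, the union of its translates is Zariski dense in $X$.
\end{itemize}
\end{definition}

Here $[R_1:s(R_1)]$ is the degree of the finite morphism $R_1\to s(R_1)$.

\begin{theorem}\label{null}
In Setup \ref{setup}, Hecke-invariant cycles satisfy $P(j)$ for all $0\le j\le d$.
\end{theorem}

\begin{proof}
Suppose not, and let $j\ge0$ be the least index for which $P(j)$ fails. Choose a closed set $R$ of least dimension which is not $j$-null. We may take it irreducible, and its codimension $r$ is greater than $j$.

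For closed sets $W$ of codimension at least $r$, put $\mu(W)=\mu_0(W)$ if $j=0$, and $\mu(W)=e(I_W)$ if $j\ge1$. Then $\mu(R)>0$, by Lemma \ref{calculus}(iii) when $j\geq 1$. All sets of codimension greater than $r$ are $j$-null. So $\mu$ is additive on finite unions of distinct irreducible subvarieties of codimension $r$. This is clear for $j=0$, and it follows from Lemma \ref{calculus}(ii) for $j\ge1$.

Let $s\colon X_1\to X$ be a connected finite \'etale cover, equipped with $s^*H$ and $s^*C_p$. Pullback by $s$ multiplies $\mu_0$ and $e$ by $\deg s$. Every closed subset of $X_1$ lies in the preimage of a closed set of the same dimension. By Lemma \ref{calculus}(iii) and induction on $i$, it follows that $P(i)$ holds on $X_1$ for $i<j$. In the same way, sets of codimension greater than $r$ in $X_1$ are $j$-null. So $\mu$ is defined and additive on $X_1$ as well.

We claim that
\begin{equation}\label{cover}
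\mu(R_1)=[R_1:s(R_1)]\;\mu(s(R_1))
\end{equation}
for every irreducible $R_1\subset X_1$ of codimension $r$. If $s$ is Galois, the components of $s^{-1}(s(R_1))$ are permuted transitively, and so they have the same value of $\mu$. There are $\deg s/[R_1:s(R_1)]$ of them, and their values add up to $\deg s\cdot\mu(s(R_1))$. This gives \eqref{cover}. In general, apply the Galois case to a Galois closure $X_2\to X$ of $s$ and to $X_2\to X_1$.

By (H1), the two maps of a correspondence induce the same function $\mu$ on $X_1$. So \eqref{cover} and (H2) show that $\mu(R')/\deg R'$ has the same value $\kappa>0$ for all translates $R'$ of $R$. By (H3) there are infinitely many translates, and each has $\deg R'\ge1$. Hence there are finite unions $W$ of translates whose total degree $\Delta$ is arbitrarily large, and
\[
\mu(W)=\kappa\Delta .
\]

If $j=0$, this contradicts $\mu_0(W)\le h$. If $j\ge1$, let $\Sigma$ be the closure of $\pi(W)$. It has pure codimension $r$ and degree at most $\Delta$, and $I_\Sigma\cdot\sO_X\subset I_W$. Lemmata \ref{calculus}(i) and \ref{interpolation} give $\kappa\Delta\le c\,\Delta^{j/r}$. This is impossible for large $\Delta$.
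\end{proof}

\section{Supersingular points}

We use the notation of Appendix \ref{appendix}. We fix $d$ with $0\le d<n/2$, and write $Z_p=Z_{d,p}$ and $w_p=\deg Z_p$. A sequence of real numbers converges if it has the same limit along every non-principal ultrafilter. So we may keep the conventions of the previous section.

\subsection{The Gauss map}

The tangent bundle $T_S=\Hom(F^1,F^0/F^1)$ carries a nondegenerate quadratic form with values in $\lambda^{-2}$. Let $q\colon X\to S$ be the bundle of isotropic $d$-planes in $T_S$, and let $\sT\subset q^*T_S$ be the tautological subbundle. The fibres of $q$ are irreducible, because $d<n/2$. Let $\nu\colon Y_p\to Z_p$ be the normalization.

\begin{lemma}\label{gauss}
The variety $Y_p$ is smooth, and $\nu$ is unramified. The tangent spaces of $Y_p$ map to isotropic subspaces of $T_{S_p}$. The divisor $(d+1)\nu^*\lambda-K_{Y_p}$ is nef.
\end{lemma}

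\begin{proof}
Each component of $Z_p$ is the image of a finite unramified map from a smooth projective variety $Y_\Lambda$ of dimension $d$, where $\Lambda$ has type $2d+2$. The induced map from $Y_\Lambda$ to a component of $Y_p$ is unramified and dominant, with normal target. So it is \'etale. This proves the first assertion, and it suffices to check the others on $Y_\Lambda$.

By \eqref{special}, there is a map $\Lambda^\vee\otimes\sO_{Y_\Lambda}\to F^0V_{\dR}$ which respects the quadratic forms and sends $\Lambda^\vee$ to horizontal sections. Let $\sN$ be its image, and let $\sK\subset\sN$ be the image of $p\Lambda\otimes\sO_{Y_\Lambda}$.

At a closed point $y$, the fibre of $V_{\dR}$ is $L_y/pL_y$. Since $L_y$ is self-dual and contains $\Lambda^\vee$, we have
\[
pL_y\subset p\Lambda_W\subset\Lambda_W^\vee\subset L_y\subset\Lambda_W,
\]
and both $L_y/\Lambda_W^\vee$ and $\Lambda_W/L_y$ have dimension $d+1$. So $\sN$ is a subbundle of corank $d+1$, and $\sK$ is a subbundle of rank $d+1$. They are orthogonal, because $p\Lambda$ and $\Lambda^\vee$ pair into $p\Z_p$. Hence $\sK=\sN^\perp$.

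It follows that $\sK$ is isotropic and contains $F^1=(F^0)^\perp$. It is generated by horizontal global sections. Thus the derivative of a section of $F^1$ along $Y_\Lambda$ lies in $\sK$. The map $Y_\Lambda\to S_p$ is unramified, so a comparison of ranks gives
\[
T_{Y_\Lambda}=\Hom(F^1,\sK/F^1).
\]
This subbundle of $T_{S_p}$ is isotropic. Taking determinants, we get $(d+1)\lambda-K_{Y_\Lambda}=\det\sK$, which is globally generated.
\end{proof}

The tangent spaces define a lift $g_p\colon Y_p\to X_p$ of $\nu$, with $g_p^*\sT=T_{Y_p}$. Put $C_p=g_{p*}[Y_p]$. Then $q_*C_p=Z_p$, and $Y_p$ is the normalization of the support of $C_p$.

\begin{proposition}\label{lift invariant}
For a suitable $\pi\colon X\to\PP^N$, the cycles $C_p$ and the numbers $w_p$ satisfy Setup \ref{setup}, and the $C_p$ are Hecke-invariant.
\end{proposition}

\begin{proof}
Let $\bar S$, $\bar\lambda$ and $\bar T$ be as in Appendix \ref{appendix}. Let $\bar X$ be the closure of $X$ in the Grassmann bundle of $d$-planes in $\bar T$, with tautological bundle $\bar\sT$. Put
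\[
\bar H=\det\bar\sT^\vee\otimes\bar\lambda^{b}.
\]
A power of $\bar\lambda$ is the pullback of an ample bundle on the Baily--Borel compactification, and $\det\sT^\vee$ is very ample relative to $S$. So for $b$ large and divisible, the sections of $\bar H$ on $\bar X$ embed $X$ in a projective space. Let $\pi$ be a general linear projection to $\PP^N$, where $N=\dim X$. Then $H=\bar H|_X$.

We have $g_p^*H=K_{Y_p}+b\,\nu^*\lambda$. This divisor is nef, and so is $(b+d+1)\nu^*\lambda-g_p^*H$ by Lemma \ref{gauss}. Hence
\[
H^d\cdot C_p\le(b+d+1)^d\,w_p .
\]

A Hecke correspondence $s,t\colon S_g\to S$ identifies the two pullbacks of $V_{\dR}$, together with their filtrations and quadratic forms. So it lifts to a correspondence $X_g$ on $X$. For large $p$ we have $s^{-1}(Z_p)=t^{-1}(Z_p)$. Normalization and the Gauss map commute with \'etale base change. This proves (H1).

Define $\deg R$ to be the volume of the restriction of $\bar H$ to the closure of $R$ in $\bar X$. It is at least the degree of the closure of $\pi(R)$. Choose a normal crossings compactification of $S_g$ to which $s$ and $t$ extend as maps to $\bar S$. The two pullbacks of $(\bar\lambda,\bar T)$ agree there. So $X_g$ has a compactification on which the two pullbacks of $\bar H$ agree. Under a generically finite morphism, the volume of a line bundle is multiplied by the degree. This proves (H2).

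Finally, $G(\R)$ acts transitively on the bundle of isotropic $d$-planes over the symmetric domain, and $G(\Q)$ is dense in $G(\R)$. So the translates of any point are dense in $X(\C)$. This proves (H3).
\end{proof}

\subsection{The limiting cycle class}

\begin{proposition}\label{class}
Suppose that $d\ge1$. Let $M\subset S$ be an irreducible closed subvariety of codimension $d$. Then
\[
\lim\frac{Z_p\cdot M_p}{w_p}=\frac{\vol(M)}{\vol(S)}.
\]
\end{proposition}

\begin{proof}
For a cycle $\alpha$ of codimension $d$ on $S$, put $z(\alpha)=\lim\,(Z_p\cdot\alpha_p)/w_p$. This is finite by \eqref{bound}. Suppose that the class of $\alpha$ in $H^{2d}(S(\C),\Q)$ is zero. For large $p$, the variety $S$ has good reduction together with a normal crossings compactification. By specialization, the $\ell$-adic class of $\alpha_p$ is then zero. Since $Z_p$ is projective, $z(\alpha)=0$.

Put $m=n-d$. By Poincar\'e duality, there is therefore a closed real $2m$-form $\eta$ with compact support on $S(\C)$ such that $z(\alpha)=\int_\alpha\eta$ for all $\alpha$. Since $z(\lambda^d)=1$, we have $\int_S\omega^d\wedge\eta=1$.

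For a Hecke correspondence $s,t\colon S_g\to S$, put $\eta_g=s_*t^*\eta/\deg s$. The identity $s^*Z_p=t^*Z_p$ and the projection formula give
\[
z(M)=\frac{z(t_*s^*M)}{\deg s}=\int_M\eta_g .
\]

Since $d\ge1$, we have $n\ge3$. So $G$ is almost simple and simply connected, and $G(\R)$ is not compact. A theorem of Clozel--Oh--Ullmo \cite[\S1]{COU} then says that the normalized Hecke translates of a compactly supported continuous function on $\Gamma\backslash G(\R)$ converge pointwise to its mean, as the degree of the correspondence tends to infinity. Apply this to the coefficients of $\eta$ in a left-invariant frame on $\Gamma\backslash G(\R)$. We find that the forms $\eta_g$ are uniformly bounded, and that they converge pointwise to a $G(\R)$-invariant form $\bar\eta$. The volumes of $M$ and $S$ are finite. So dominated convergence gives
\[
z(M)=\int_M\bar\eta,\qquad\int_S\omega^d\wedge\bar\eta=1 .
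\]

The space of invariant $2m$-forms is isomorphic to $H^{2m}$ of the compact dual, which is a quadric of dimension $n$. As $2m\ne n$, it is spanned by $\omega^m$. Hence $\bar\eta=\omega^m/\vol(S)$.
\end{proof}

\subsection{The mass formula}

Let $M\subset S$ be smooth, irreducible and locally closed of codimension $d$. We call a closed point $y\in Y_p$ \emph{transversal} if $\nu(y)\in M_p$ and the image of $T_yY_p$ is complementary to $T_{\nu(y)}M_p$. Thus $\tau_p(M)$ is the number of transversal points.

\begin{theorem}\label{mass}
We have $\displaystyle\lim_{p\to\infty}\tau_p(M)/w_p=\vol(M)/\vol(S)$.
\end{theorem}

We need one local statement.

\begin{lemma}\label{newton}
Let $k$ be a field of characteristic $p$. Let $\phi=(\phi_1,\dots,\phi_d)$ be power series in $k[[x_1,\dots,x_d]]$ whose Jacobian determinant $J_\phi$ vanishes at the origin. Then for every arc $\xi\in(u\,k[[u]])^d$,
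\[
\min_i\ord\phi_i(\xi)\le2\ord J_\phi(\xi).
\]
\end{lemma}

\begin{proof}
Suppose not. Then $c=\ord J_\phi(\xi)$ is finite and positive, and $\ord\phi_i(\xi)>2c$ for all $i$. By Hensel's lemma there is an arc $\xi'\equiv\xi\pmod{u^{c+1}}$ with $\phi(\xi')=0$. We have $\ord J_\phi(\xi')=c$, so $\xi'$ is not constant. Write $\xi'(u)=\xi''(u^{p^e})$ with $d\xi''/du\ne0$. Differentiating $\phi(\xi'')=0$ gives $J_\phi(\xi'')=0$. Hence $J_\phi(\xi')=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
By Proposition \ref{lift invariant} and Theorem \ref{null}, the cycles $C_p$ satisfy $P(0),\dots,P(d)$. If $d=0$, then $M$ is open in $S=X$, and the assertion is $P(0)$ for its complement. So assume $d\ge1$.

Let $\bar M$ be the closure of $M$ in $S$. Let $I$ and $I_\partial$ be the pullbacks to $X$ of the ideals of $\bar M$ and of $\bar M\setminus M$. Let $J$ be the ideal on $X$ generated locally by the determinants $\det(d\phi_i(v_l))$. Here $\phi_1,\dots,\phi_d$ are local functions on $S$ vanishing on $\bar M$, and $v_1,\dots,v_d$ is a local frame of $\sT$. Put
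\[
\fw=I+J\,I_\partial .
\]
The zero set of $\fw$ consists of the points over $\bar M\setminus M$, together with the isotropic $d$-planes at points $x\in M$ which meet $T_xM$ nontrivially.

We claim that this set has codimension greater than $d$. For $x\in M$, the space $T_xM$ has dimension $n-d>n/2$, so it is not isotropic. Hence $\PP(T_xM)$ meets the quadric of isotropic lines in $T_xS$ in dimension $n-d-2$. This quadric is homogeneous of dimension $n-2$. So a general translate of an isotropic $\PP^{d-1}$ is disjoint from $\PP(T_xM)$. Thus the zero set of $\fw$ is a proper closed subset of the irreducible variety $q^{-1}(\bar M)$, and the claim follows.

Choose a model $\beta\colon X'\to X$ which is an isomorphism outside $q^{-1}(\bar M)$, and on which $I$ and $\fw$ are invertible. Put $D=D_I$, and choose $a$ such that $L=aH-D$ is globally generated. By the claim and $P(d)$,
\begin{equation}\label{error}
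\br{D_\fw L^{d-1}}=0 .
\end{equation}
For dimension reasons $\beta_*(D^i)=0$ for $0<i<d$. The class $(-1)^{d-1}\beta_*(D^d)$ is the leading term of the Segre class of $q^{-1}(\bar M)$ in $X$, which is $[q^{-1}(\bar M)]$. So $\beta_*(DL^{d-1})=q^*[\bar M]$. By Lemma \ref{pushforward} and Proposition \ref{class},
\begin{equation}\label{main term}
\br{DL^{d-1}}=\vol(M)/\vol(S).
\end{equation}

Let $Y'$ be the normalization of the support of $C'_p$. It maps birationally onto the union of those components of $Y_p$ which do not map into $\bar M_p$. At a transversal point $y$, the ideal $I$ generates the maximal ideal of the regular local ring $\sO_{Y_p,y}$. So the part of $D|_{Y'}$ over $y$ has degree $1$ against $L^{d-1}$.

Let $E$ be a prime component of $D|_{Y'}$ which does not lie over a transversal point. We show that
\begin{equation}\label{compare}
\ord_E(I)\le2\ord_E(\fw).
\end{equation}
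Take an arc in $Y'$ which crosses $E$ transversally at a general point. Let $\xi$ be its image in $Y_p$, and let $y$ be the centre of $\xi$. The point $y$ maps to $\bar M_p$, and it is not transversal. The orders of $I$ and $\fw$ along $\xi$ equal their orders along $E$. So it suffices to prove that $\ord_\xi I\le2\ord_\xi(JI_\partial)$.

Since $g_p^*\sT=T_{Y_p}$, the ideal $J\sO_{Y_p,y}$ is generated by Jacobian determinants of $d$-tuples of elements of $I\sO_{Y_p,y}$. Suppose first that all of them vanish at $y$. Choose one of least order along $\xi$. Lemma \ref{newton} gives $\ord_\xi I\le2\ord_\xi J$.

Suppose next that one of them is a unit at $y$. Then $I$ generates the maximal ideal at $y$. As $y$ is not transversal, it must map to $\bar M_p\setminus M_p$. Hence $\ord_\xi I\le\ord_\xi I_\partial$. This proves \eqref{compare}.

As $L$ is nef on $Y'$, we conclude that
\[
0\le D\cdot L^{d-1}\cdot C_p'-\tau_p(M)\le2\,D_\fw\cdot L^{d-1}\cdot C'_p .
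\]
Divide by $w_p$, and apply \eqref{error} and \eqref{main term}.
\end{proof}

\subsection{Families of K3 type}

\begin{theorem}\label{families}
Let $f\colon\sX\to B$ be a family of K3 type with $m$ moduli, and put $n=b_2-\rho-2$. If $m>n/2$, then $f_p$ has a supersingular fibre for all large $p$.
\end{theorem}

\begin{proof}
We may replace $B$ by any connected variety which is \'etale over it. So we may assume that the rational N\'eron--Severi group of the geometric generic fibre is spanned by line bundles on $\sX$. Then
\[
R^2f_*\Q(1)=\Q^\rho\oplus\mathbb T,
\]
where $\mathbb T$ is the transcendental part. It is a polarized variation of Hodge structure with Hodge numbers $(1,n,1)$. With the appropriate sign, its fibre $V$ has signature $(n,2)$. Note that $n\ge m\ge1$.

Let $S$ be a Shimura variety for $V$ as in Appendix \ref{appendix}. After a further finite \'etale cover of $B$, there is a period map $\varphi\colon B_\C\to S_\C$ with $\varphi^*V\cong\mathbb T$. It is algebraic by Borel's theorem \cite{Bo}, and its image has dimension $m$.

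We first show that the monodromy of $\mathbb T$ is Zariski dense in $\SO(V)$. If $n\le2$, then $m=n$ and $\varphi$ is dominant. The monodromy then has finite index in an arithmetic group, and so it is dense. Let $n\ge3$. By Zarhin \cite{Za}, the endomorphism algebra of a very general fibre of $\mathbb T$ is a totally real or CM field $E$. The Hodge group is the corresponding special orthogonal or unitary group of $V$ over $E$. Its period domain has dimension at most $(n+2)/[E:\Q]-1$, which is at most $n/2$ if $E\ne\Q$. So $E=\Q$. The connected monodromy group is normal in the Hodge group $\SO(V)$ by \cite{An}, and it is nontrivial since $m>0$. As $\SO(V)$ is almost simple, the two groups are equal.

Spread $\varphi$ out over a connected $\Qbar$-variety, and specialize it at a $\Qbar$-point. For a general such point, this changes neither the dimension of the image nor the isomorphism class of the local system $\varphi^*V$. We use only these two properties of $\varphi$. So we may assume that it is defined over $\Qbar$.

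Descend everything to a number field $F$. The $\ell$-adic local systems $\mathbb T_\ell$ and $\varphi^*V_\ell$ on $B_F$ are self-dual. Geometrically they are isomorphic and absolutely irreducible. So they differ by a character of $\mathrm{Gal}(\Qbar/F)$ of order at most two. After enlarging $F$, they are isomorphic. The isomorphism extends over a smooth spreading-out of $B_F$, since such a scheme is normal.

Let $M\subset\varphi(B)$ be a smooth dense open subset of the closure of the image. Its codimension is $d=n-m<n/2$. For large $p$ we have $M_p\subset\varphi_p(B_p)$, and $M_p$ meets $Z_{d,p}$ by Theorem \ref{mass}. Let $x$ be a point of $B_p$ above such an intersection point. The eigenvalues of Frobenius on $V_\ell$ at $\varphi_p(x)$ are roots of unity. So the same holds for $H^2(\sX_x,\Q_\ell(1))=\Q_\ell^\rho\oplus\mathbb T_{\ell,x}$.
\end{proof}

\begin{corollary}\label{K3}
Every smooth projective family of K3 surfaces over a number field with at least ten moduli has a supersingular fibre modulo every large prime. There is a family over $\Q$ with nine moduli which has no supersingular fibre modulo any prime $p\equiv1\pmod3$.
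\end{corollary}

\begin{proof}
For K3 surfaces $n=20-\rho\le19$. So the first assertion follows from Theorem \ref{families}.

For the second, take the smooth surfaces in $\PP^4$ of the form
\[
Q(x_0,\dots,x_3)=0,\qquad x_4^3=P(x_0,\dots,x_3),
\]
with $Q$ a quadric and $P$ a cubic. They are K3 surfaces, and they have nine moduli \cite{Ko}. Let $p\equiv1\pmod3$. The automorphism of order three which scales $x_4$ acts on $H^0(\Omega^2)$ by a nontrivial character $\chi$, and on $H^2(\sO)$ by $\chi^{-1}$. Since $\chi$ takes values in $\Z_p$, the $\chi$-eigenspace of $H^2_{\mathrm{crys}}$ is a direct summand as an $F$-crystal. Its Hodge slopes are $2,1,\dots,1$. The Newton and Hodge polygons have the same endpoints, so its Newton slopes are not all equal to $1$. Hence the surface is not supersingular.
\end{proof}

\appendix

\section{Orthogonal Shimura varieties and their supersingular loci}\label{appendix}

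We state here the facts on Shimura varieties which are used above. They are taken from Kisin \cite{Ki}, Madapusi Pera \cite[\S\S3--4]{MP} and Howard--Pappas \cite{HP}.

Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, with $n\ge1$, and put $G=\Spin(V)$. Let $S$ be a connected component over $\Qbar$ of the Shimura variety of $\GSpin(V)$ at a sufficiently small neat level. Then $S(\C)$ is the quotient of the symmetric domain of $G(\R)$ by a congruence subgroup $\Gamma\subset G(\Q)$. For $g\in G(\Q)$, the group $\Gamma\cap g^{-1}\Gamma g$ defines a Hecke correspondence $s,t\colon S_g\to S$.

The representation $V$ gives a variation of Hodge structure on $S$. It has an $\ell$-adic realization $V_\ell$, and a de Rham realization $V_{\dR}$ with filtration $F^1\subset F^0=(F^1)^\perp$. We put $\lambda=F^1$. The connection induces an isomorphism $T_S\cong\Hom(F^1,F^0/F^1)$.

Let $\bar S$ be a projective normal crossings compactification of $S$ which dominates the Baily--Borel compactification. The local monodromies are unipotent. So $F^1$ and $F^0$ have canonical extensions to $\bar S$, which are compatible with pullback \cite{Sc}. They give extensions $\bar\lambda$ and $\bar T$ of $\lambda$ and $T_S$. A power of $\bar\lambda$ is the pullback of an ample bundle on the Baily--Borel compactification, and every subvariety of $S$ has finite volume \cite{Mu}.

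For large $p$, the variety $S_p$ is a component of the special fibre of the integral canonical model. The objects above extend to this model, and the description of the tangent bundle remains valid. For fixed $g$ and large $p$, the correspondence $S_g$ reduces to a component of a prime-to-$p$ Hecke correspondence. The \emph{supersingular locus} is the locus where the Kuga--Satake abelian variety is supersingular. Since $V_\ell$ is contained in the endomorphisms of its $H^1$, the eigenvalues of Frobenius on $V_\ell$ are roots of unity at the closed points of this locus.

We now recall \cite[Theorems A and D, and \S\S5--7]{HP}. Put $W=W(\overline\F_p)$. The supersingular locus is nonempty, and it is uniformized by a Rapoport--Zink space $\RZ$. The uniformization identifies completed local rings, and it is compatible with prime-to-$p$ Hecke correspondences. The special quasi-endomorphisms of the framing $p$-divisible group form a quadratic space of dimension $n+2$ over $\Q_p$. A \emph{vertex lattice} is a $\Z_p$-lattice $\Lambda$ in this space with $p\Lambda\subset\Lambda^\vee\subset\Lambda$. Its \emph{type} is $\dim_{\F_p}\Lambda/\Lambda^\vee$. The types are the even integers from $2$ to $t_{\max}$. Here $t_{\max}=n+1$ if $n$ is odd, and $t_{\max}\in\{n,n+2\}$ if $n$ is even. In particular, the type $2d+2$ occurs whenever $0\le d<n/2$.

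Let $Y_\Lambda$ be a connected component of the reduced locus in $\RZ$ on which the elements of $\Lambda^\vee$ are endomorphisms. If $\Lambda$ has type $2d+2$, then $Y_\Lambda$ is a smooth projective variety of dimension $d$. The de Rham realizations of these endomorphisms are horizontal sections of $F^0V_{\dR}$. They define a map
\begin{equation}\label{special}
\Lambda^\vee\otimes\sO_{Y_\Lambda}\longrightarrow F^0V_{\dR}|_{Y_\Lambda}
\end{equation}
which respects the quadratic forms. At a closed point $y$, the crystalline realization of $V$ is a self-dual $W$-lattice $L_y$ containing $\Lambda^\vee_W=\Lambda^\vee\otimes W$. The fibre of \eqref{special} at $y$ is the reduction of this inclusion modulo $p$.

We define $Z_{d,p}\subset S_p$ to be the reduced union of the images of the $Y_\Lambda$ of type $2d+2$ under the uniformization. This is a finite union. It is stable under prime-to-$p$ Hecke correspondences. It is nonempty, because these correspondences permute the connected components of the Shimura variety transitively.

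\end{document}
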